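\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\qq}{{\bf Q}}
\newcommand{\nn}{{\bf N}}
\newcommand{\zz}{{\bf Z}}
\newcommand{\cc}{{\bf C}}
\newcommand{\oo}{{\cal O}}
\newcommand{\ra}{\rightarrow}
\newcommand{\ord}{{\rm ord}}
\newcommand{\mult}{{\rm mult}}
\newcommand{\supp}{{\rm Supp}}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof of #1}\ \ }
\newcommand{\done}{\hfill$\Box$\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\setcounter{section}{-1}
\title{Dimension--free bounds for higher Seshadri constants at very general points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We prove lower bounds for the local positivity of a nef and big line bundle at
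a very general point which do not deteriorate as the dimension grows. They
concern Seshadri constants measured on subvarieties whose dimension is a fixed
fraction of the ambient dimension.

\begin{definition}
Let $X$ be a projective variety of dimension $d$, $x\in X$ a smooth point, and
$A$ a nef line bundle on $X$. For $1\le k\le d$, the $k$--dimensional Seshadri
constant of $A$ at $x$ is
$$
\epsilon_k(x,A)=\inf_{V\ni x}\left(\frac{A^k\cdot V}{\mult_x(V)}\right)^{1/k},
$$
where $V$ ranges over the $k$--dimensional subvarieties of $X$ containing $x$.
\end{definition}

\noindent
Thus $\epsilon_1$ is the usual Seshadri constant, and
$\epsilon_k\ge\epsilon_1$ for all $k$ by \cite[5.1.9]{L1}. The higher constants
are studied, for example, in \cite{RR,Fg}.

Suppose that $A$ is also big and that $\eta\in X$ is very general. Ein and
Lazarsfeld \cite{el} proved that $\epsilon_1(\eta,A)\ge1$ on surfaces. The same
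inequality in higher dimension (see \cite[5.2.4]{L1}) would mean that
$\mult_\eta(V)\le A^k\cdot V$ for every $V$ and every $k$. Ein, K\"uchle, and
Lazarsfeld \cite{ekl} proved that $\epsilon_1(\eta,A)\ge1/d$. Nakamaye \cite{N}
raised this to $(3d+1)/3d^2$ and singled out a bound independent of $d$ as the
real objective. Balla\"y \cite{B} reached $(d+1)^{1/d-1}$. All these bounds are
asymptotic to $1/d$. To our knowledge, the general bounds for $\epsilon_k$ in
the literature, for $k<d$, are the ones inherited from $\epsilon_1$. They allow
the multiplicity of $V$ to exceed its degree by a factor of about $d^k$. Our
main result is the following.

\begin{theorem}\label{main}
Let $X$ be a projective variety of dimension $d$, $A$ a nef and big line bundle
on $X$, and $\eta\in X$ a very general point. Every subvariety $V$ of dimension
$k\ge1$ through $\eta$ satisfies
$$
\mult_\eta(V)\le 6^d\,(A^k\cdot V)
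\qquad\mbox{and}\qquad
\mult_\eta(V)\le e^{5\sqrt{k(d-k)}}\,(A^k\cdot V).
$$
In particular
$$
\epsilon_k(\eta,A)\ge\frac1{36}\quad\mbox{for all } k\ge \frac d2,
$$
and $\epsilon_k(\eta,A)\ge\exp\bigl(-5\sqrt{d/k-1}\bigr)$ for all $k$.
\end{theorem}

The last bound depends only on $k/d$. As $k/d\ra1$ it tends to the
Ein--Lazarsfeld value $1$, which is attained by projective space. When $k/d$ is
small, a second argument does better.

\begin{theorem}\label{small}
Under the same hypotheses, for $1\le k\le d$,
$$
\epsilon_k(\eta,A)\ge\exp\left(-\Bigl(5+\log\frac dk\Bigr)^2\right).
$$
\end{theorem}

We do not improve the known bounds for $\epsilon_1$ itself. Like the arguments
of \cite{ekl,B}, ours use the integrality of $A$ only through the fact that
subvarieties through $\eta$ have degree at least one. An example at the end of
\S3 shows that this fact alone cannot give a dimension--free bound for
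$\epsilon_1$, and cannot replace $6^d$ by a subexponential function. What we
obtain for curves is that those of small Seshadri ratio occupy only a bounded
fraction of the dimension.

\begin{corollary}\label{curves}
Under the same hypotheses, let $0<t<1$. The curves $C\ni\eta$ with
$A\cdot C\le t\,\mult_\eta(C)$ all lie in a closed subset of $X$ of dimension
at most
$$
\frac{25}{25+(\log t)^2}\;d .
$$
For $t=1/36$ they lie in a closed subset of dimension at most $d/2$.
\end{corollary}

The method of \cite{N} is to bound from below the largest multiplicity $m(A)$
which can be imposed at $\eta$. We use instead an {\em upper} bound for the
analogous number at many points. Let $m_r(A)$ be the supremum of those $t$ for
which some effective $\qq$--divisor, $\qq$--linearly equivalent to $A$, has
multiplicity at least $t$ at each of $r$ very general points.

\begin{theorem}\label{many}
Let $A$ be a nef and big line bundle on a projective variety of dimension $d$.
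Let $r>A^d$ be an integer and put $\theta=(A^d/r)^{1/d}$. Then
$$
\theta\le m_r(A)\le\theta\left(1+\frac{2}{\log(1/\theta)}\right).
$$
\end{theorem}

This is an inequality of Nagata type. Sharper results are known for very large
$r$: see K\"uchle \cite{K} when $\theta\le\epsilon_1(\eta,A)$, and \cite{O},
which gives $m_r(A)=\theta$ for ample $A$ once $r$ exceeds a threshold depending
on $(X,A)$. The point of Theorem \ref{many} is that it applies to a fixed
$\theta$, such as $1/e$, on every variety of every dimension. It says that a
section of $nA$ is determined by jets of controlled order at $r$ points. By
symmetry each point must then carry many jets, and counting them gives Theorem
\ref{main}.

Several ingredients come from earlier work. Lemma \ref{diff} is a version for
several points of the differentiation lemma of \cite{ekl}. The numbers
$\beta_k$ of \S1 extend the successive minima of Ambro and Ito \cite{AI}.
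Applying B\'ezout's theorem to many copies of one subvariety is familiar from
zero estimates \cite{P}. For a single point, the count in \S2 is close to the
volume bounds of \cite{N,AI} and to the description of generic infinitesimal
Newton--Okounkov bodies by Fulger and Lozovanu \cite{FL}. Divisors which are
singular at all but one of the points, used in \S3, appear in \cite{K}. The new
step is to choose $r$ so that the volume per point is exponentially small in
$d$, while every subvariety through one of the points still has degree at least
one. This forces most of the successive minima to be nearly equal.

\bigskip
\noindent
{\bf Notation and Conventions}

\begin{itemize}
\item We work over $\cc$. Varieties and subvarieties are irreducible, and
logarithms are natural. None of our statements is affected by passing to a
resolution, so we assume that $X$ is smooth.

\item In the proofs, $A$ may be any nef and big $\qq$--divisor such that
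\begin{equation}\label{H}
A^{\dim V}\cdot V\ge1
\end{equation}
for every subvariety $V$ not contained in a fixed countable union of proper
closed subsets. A nef and big line bundle has this property. Indeed, write
$A\sim_\qq H+E$ with $H$ ample and $E$ effective. If $V\not\subset\supp(E)$,
then $A|V$ is nef and big, so its degree is a positive integer.

\item $|A|_\qq$ is the set of effective $\qq$--divisors $D\sim_\qq A$. In
$H^0(X,nA)$ the integer $n$ is always taken so that $nA$ is integral.

\item $\ord_V(D)$ and $\mult_V(W)$ are the multiplicities of $D$ and $W$ at a
general point of $V$.

\item We fix a countable algebraically closed field $K\subset\cc$ over which
$X$, $A$, and the closed subsets excluded in (\ref{H}) are defined. A point of
$X^r$ is {\em generic} if it lies in no proper closed subset defined over $K$.
A very general point is generic, and $\eta$ always denotes a generic point of
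$X$.

\item The group ${\rm Aut}(\cc/K)$ acts transitively on the generic points of
$X^r$. It also acts on subvarieties and on $|A|_\qq$, preserving dimensions,
degrees, and multiplicities. Images under this action are called
{\em conjugates}. In particular, any permutation of the entries of a generic
point of $X^r$ is induced by an element of this group.
\end{itemize}

\section{Multiplicities at several points}

In \cite{ekl} one raises the multiplicity imposed at $\eta$ and follows the
growth of the base locus. Differentiation shows that once a subvariety has
entered the base locus, divisors of higher multiplicity at $\eta$ are
correspondingly singular along it. We do the same at $r$ points at once. By
symmetry the base locus then contains many copies of each subvariety, and
B\'ezout's theorem limits how singular the divisors can be along all of them.

Fix a generic point $(\eta_1,\dots,\eta_r)\in X^r$.

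\begin{definition}
For a subvariety $V$ containing at least one $\eta_j$, let
$$
\beta(V)=\sup\Bigl\{\min_{1\le j\le r}\mult_{\eta_j}(D)\ :\
D\in|A|_\qq,\ V\not\subset\supp(D)\Bigr\}.
$$
For $0\le k\le d$, let $\beta_k$ be the infimum of $\beta(V)$ over all such $V$
of dimension $k$. When $r=1$ we write $\alpha(V)$ and $\alpha_k$ instead.
\end{definition}

\noindent
The supremum is over a non--empty set, because a generic point is not in the
stable base locus of $A$. Since $V\subset W$ implies $\beta(V)\le\beta(W)$, we
have
$$
0=\beta_0\le\beta_1\le\dots\le\beta_d=m_r(A)<\infty .
$$
Comparing $h^0(X,nA)=A^dn^d/d!+O(n^{d-1})$ with the number of conditions
imposed by the points gives, for every $r\ge1$,
\begin{equation}\label{rr}
m_r(A)\ge(A^d/r)^{1/d}.
\end{equation}

\begin{lemma}\label{diff}
Suppose that the subvariety $V$ contains $p\ge1$ of the points $\eta_j$, and
that $D\in|A|_\qq$ has multiplicity at least $b$ at all $r$ points. Then
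$$
\ord_V(D)\ge p\,(b-\beta(V)).
$$
\end{lemma}

\pf{Lemma \ref{diff}}
We may assume that $b>\beta(V)$. Take $n$ sufficiently divisible that $nD$ is
the divisor of some $s\in H^0(X,nA)$, and put
$$
h=\lfloor n\beta(V)\rfloor+1,\qquad q=\lceil nb\rceil-h\ge0 .
$$
For $x=(x_1,\dots,x_r)\in X^r$, let $W_x(l)\subset H^0(X,nA)$ be the space of
sections vanishing to order at least $l$ at every $x_j$. Write
$x^0=(\eta_1,\dots,\eta_r)$. Then $s\in W_{x^0}(h+q)$, and every member of
$W_{x^0}(h)$ vanishes on $V$.

Choose an open set $U\subset X$ with \'etale coordinates, and a non--empty
affine open set $S\subset U^r$ over which the spaces $W_x(h)$ and $W_x(h+q)$
form subbundles of the trivial bundle. These choices can be made over $K$, so
$x^0\in S$. Extend $s$ to a section $\sigma$ of the second subbundle, and view
$\sigma=\sigma(x,z)$ as a section of the pull--back of $nA$ to $S\times X$. It
vanishes to order at least $h+q$ along each $\Delta_j=\{z=x_j\}$.

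The set
$$
Z=\{(x,z)\in S\times X:\ \mbox{every member of $W_x(h)$ vanishes at $z$}\}
$$
is closed and defined over $K$, and so are its irreducible components. Let
$Z_0$ be a component containing $\{x^0\}\times V$. Suppose that $\eta_j\in V$.
Then $(x^0,\eta_j)\in Z_0$, and since $x^0$ is generic, $\Delta_j\subset Z_0$.
Hence the projection $S\times X\ra X^{r-1}\times X$ which forgets $x_j$ is
dominant on $Z_0$. By generic smoothness, the $d$ coordinate vector fields in
the variable $x_j$ span the normal space of $Z_0$ at a general point $w$. This
holds for each of the $p$ indices with $\eta_j\in V$.

Let $\nu$ be the order of $\sigma$ along $Z_0$, and suppose that $\nu\le pq$.
The rule
$$
(\xi_1,\dots,\xi_\nu)\longmapsto(\xi_1\cdots\xi_\nu\sigma)(w)
$$
defines a non--zero $\nu$--linear form on the normal space at $w$. Distribute
its $\nu$ arguments among the $p$ indices, at most $q$ to each. By
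multilinearity the form is non--zero on some choice of coordinate vector fields
in the corresponding variables. We obtain a partial derivative $\partial$ in
the variables $x$, of order at most $q$ in each $x_j$, with
$\partial\sigma(w)\ne0$.

On the other hand, vector fields in $x_l$ are tangent to $\Delta_j$ when
$l\ne j$, while a vector field in $x_j$ lowers the order along $\Delta_j$ by at
most one. So $\partial\sigma$ has order at least $h$ along every $\Delta_j$.
Therefore $\partial\sigma(x,\cdot)\in W_x(h)$ for all $x\in S$, and
$\partial\sigma$ vanishes on $Z$. This is a contradiction.

Thus $\nu>pq$. By semicontinuity $\sigma$ has order greater than $pq$ at every
point of $Z_0$, and restricting to $\{x^0\}\times X$ gives $\ord_V(s)>pq$. Now
divide by $n$ and let $n\ra\infty$.
\done

We will use the following form of B\'ezout's theorem. It rests on the
inequality
\begin{equation}\label{fulton}
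\mult_y(D\cdot W)\ge\mult_y(D)\,\mult_y(W),
\end{equation}
valid at any point $y\in X$ for an effective $\qq$--divisor $D$ whose support
does not contain the subvariety $W$ \cite[\S12.4]{F}.

\begin{lemma}\label{bez}
Let $V_1,\dots,V_N$ be distinct subvarieties of dimension $k<d$, and let
$b_{k+1},\dots,b_d>0$. Suppose that for each subvariety $W$ of dimension $i>k$
containing some $V_l$, there is a $D\in|A|_\qq$ with $W\not\subset\supp(D)$ and
$\ord_{V_l}(D)\ge b_i$ for all $l$. Then
$$
A^d\ge b_{k+1}\cdots b_d\sum_{l=1}^N A^k\cdot V_l .
$$
\end{lemma}

\pf{Lemma \ref{bez}}
We show by induction on $i\ge k$ that every subvariety $W$ of dimension $i$
satisfies
$$
A^i\cdot W\ge b_{k+1}\cdots b_i\sum_{l=1}^N\mult_{V_l}(W)\,(A^k\cdot V_l).
$$
If $W$ contains no $V_l$, this holds because $A$ is nef. If $W=V_l$, it is an
equality. Otherwise take $D$ as in the hypothesis. The effective cycle
$D\cdot W$ has degree $A^i\cdot W$, and by (\ref{fulton}) its multiplicity along
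$V_l$ is at least $b_i\,\mult_{V_l}(W)$. Applying the inductive hypothesis to
its components proves the claim. The lemma is the case $W=X$.
\done

Together these two lemmas give the basic inequality.

\begin{lemma}\label{key}
For $0\le k<d$,
$$
\prod_{i=k+1}^d(\beta_i-\beta_k)\le\frac{A^d}{r}.
$$
\end{lemma}

\pf{Lemma \ref{key}}
We may assume that $\beta_k<\beta_{k+1}$. Choose $V$ of dimension $k$ with
$t=\beta(V)<\beta_{k+1}$, and choose $0<\delta<\beta_{k+1}-t$. Suppose that $V$
contains exactly $p$ of the points. Conjugating by automorphisms which permute
the points, we find for each $p$--element subset a conjugate of $V$ containing
exactly that subset. This gives $N=\binom rp$ distinct subvarieties $V_l$, all
with $\beta(V_l)=t$. Note that $Np\ge r$.

Let $W$ have dimension $i>k$ and contain some $V_l$. Then
$\beta(W)\ge\beta_i$, so there is a $D\in|A|_\qq$, not containing $W$, with
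multiplicity at least $\beta_i-\delta$ at all $r$ points. By Lemma \ref{diff}
its order along every $V_l$ is at least $p(\beta_i-\delta-t)$. Lemma \ref{bez}
and (\ref{H}) now give
$$
A^d\ge Np^{d-k}\prod_{i=k+1}^d(\beta_i-\delta-t)
\ge r\prod_{i=k+1}^d(\beta_i-\delta-t).
$$
Let $\delta\ra0$ and $t\ra\beta_k$.
\done

\pf{Theorem \ref{many}}
The lower bound is (\ref{rr}). For the upper bound put
$y_c=\beta_d-\beta_{d-c}$, so that $y_0=0$ and $y_d=m_r(A)$. Lemma \ref{key}
says that
\begin{equation}\label{yc}
\prod_{j=0}^{c-1}(y_c-y_j)\le\theta^d,\qquad1\le c\le d .
\end{equation}
Let $\Lambda=\log(1/\theta)>0$. We compare $y_c$ with the increasing sequence
$$
z_c=\theta\left(1+\frac2\Lambda\right)\left(\frac cd\right)^{\Lambda}.
$$
The function $-\log(1-u^\Lambda)$ is increasing on $[0,1)$, and
$1/(u(1+\Lambda u))$ is convex on $(0,\infty)$. Hence
\begin{align*}
-\frac1c\sum_{j=0}^{c-1}\log\left(1-(j/c)^\Lambda\right)
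&\le-\int_0^1\log(1-u^\Lambda)\,du=\sum_{l\ge1}\frac1{l(1+\Lambda l)}\\
&\le\int_{1/2}^\infty\frac{du}{u(1+\Lambda u)}
=\log\left(1+\frac2\Lambda\right).
\end{align*}
Since $\theta<1$ and $c(1+\log(d/c))\le d$, it follows that
\begin{equation}\label{zc}
\prod_{j=0}^{c-1}(z_c-z_j)\ge\left(\theta\,(c/d)^\Lambda\right)^c
=\theta^{\,c(1+\log(d/c))}\ge\theta^d .
\end{equation}
We claim that $y_c\le z_c$ for all $c$. This is clear for $c=0$. If $c$ were
the first index with $y_c>z_c$, we would have $y_c-y_j>z_c-z_j>0$ for all
$j<c$, and (\ref{zc}) would contradict (\ref{yc}). The case $c=d$ of the claim
is the theorem.
\done

\section{Counting jets}

An upper bound for $m_r(A)$ forces the sections of $nA$ to have many distinct
jets at $\eta$. We need to know that many of them survive restriction to a
given subvariety, however that subvariety is placed. This is true because, at a
generic point, the initial forms of sections are closed under differentiation.
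Theorem \ref{main} will follow from Theorem \ref{many} and the next lemma.

\begin{lemma}\label{count}
Let $r\ge1$ and $1\le k\le d$, and put
$$
Q=\frac{A^d}{r\binom dk\,m_r(A)^{d-k}} .
$$
Every subvariety $V\ni\eta$ of dimension $k$ satisfies
$$
A^k\cdot V\ge Q\,\mult_\eta(V)\qquad\mbox{and}\qquad\alpha(V)^k\ge Q .
$$
\end{lemma}

\pf{Lemma \ref{count}}
Write $T=m_r(A)$. Choose local coordinates $z_1,\dots,z_d$ centered at $\eta$
and a monomial order on $R=\cc[z_1,\dots,z_d]$. A non--zero section
$s\in H^0(X,nA)$ has an initial form at $\eta$, which is a homogeneous element
of $R$ of degree $\ord_\eta(s)$, well defined up to a scalar. Let
$v(s)\in\nn^d$ be the exponent of its leading monomial. Then
$v(ss')=v(s)+v(s')$. Moreover, if sections have distinct values of $v$, then
any non--trivial linear combination of them is non--zero and takes one of those
values. Put
$$
\Gamma_n=\{v(s):0\ne s\in H^0(X,nA)\},\qquad
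\Gamma_n'=\{u\in\Gamma_n:|u|\le nT\},
$$
where $|u|=u_1+\dots+u_d$.

The number of elements of $\Gamma'_n$ is the rank of the map taking a section
of $nA$ to its jet of order $\lfloor nT\rfloor$ at $\eta$. By conjugation this
rank is the same at all generic points. By the definition of $T$, no non--zero
section has order greater than $nT$ at each of $\eta_1,\dots,\eta_r$. Therefore
\begin{equation}\label{total}
\#\Gamma'_n\ge\frac{h^0(X,nA)}r=\frac{A^d}{r}\,\frac{n^d}{d!}+O(n^{d-1}).
\end{equation}

We next show that $\Gamma_n$ is closed under decreasing coordinates. Let $s$
have order $l\ge1$ and initial form $F$. As in the proof of Lemma \ref{diff},
now with one point, $s$ extends to a family of global sections $\sigma(x,z)$
vanishing to order $l$ along the diagonal. Near $(\eta,\eta)$ we can write
$$
\sigma(x,z)=\sum_{|u|\ge l}a_u(x)(z-x)^u .
$$
The value of $\partial\sigma/\partial x_i$ at $x=\eta$ is a global section of
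$nA$ of order at least $l-1$, whose part of degree $l-1$ is
$-\partial F/\partial z_i$. If the $i$--th coordinate of $v(s)$ is positive,
then $\partial F/\partial z_i\ne0$, and its leading exponent is obtained from
$v(s)$ by lowering that coordinate by one. This proves the assertion.

For a set $J\subset\{1,\dots,d\}$, let $\nn^J\subset\nn^d$ consist of the
vectors supported on $J$. Suppose that $\#J=k$. By the previous paragraph, the
coordinate projection maps $\Gamma'_n$ into $\Gamma'_n\cap\nn^J$. Each fibre has
at most $\binom{\lfloor nT\rfloor+d-k}{d-k}$ elements. So (\ref{total}) gives,
for {\em every} such $J$,
\begin{equation}\label{face}
\#(\Gamma'_n\cap\nn^J)\ge Q\,\frac{n^k}{k!}+O(n^{k-1}).
\end{equation}

Now let $I\subset R$ be the ideal of the tangent cone of $V$ at $\eta$, and let
$\Sigma\subset\nn^d$ be the set of exponents which are not leading exponents of
elements of $I$. The initial form of a section vanishing on $V$ lies in $I$. So
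a section $s$ with $v(s)\in\Sigma$ does not vanish on $V$.

The set $\Sigma$ is a finite disjoint union of sets of the form $a+\nn^J$. To
see this, take $M$ larger than every exponent in a finite set of generators of
the leading ideal of $I$, and partition $\nn^d$ according to the values of
$\min(u_i,M)$. The number of $u\in\Sigma$ with $|u|\le n$ is the length of
$\oo_{V,\eta}/m_\eta^{n+1}$, which is asymptotic to $\mu n^k/k!$ with
$\mu=\mult_\eta(V)$. Hence no piece has $\#J>k$, and exactly $\mu$ pieces have
$\#J=k$. Call these $a_l+\nn^{J_l}$, for $1\le l\le\mu$.

Since $A$ is big and $\eta$ is generic, multiples of $A$ separate jets of any
prescribed order at $\eta$. So we can fix $n_0$ with
$a_1,\dots,a_\mu\in\Gamma_{n_0}$. Then $\Gamma_{n+n_0}\cap\Sigma$ contains the
$\mu$ disjoint sets
$$
a_l+(\Gamma'_n\cap\nn^{J_l}).
$$
Choose one section of $(n+n_0)A$ for each exponent in these sets. Every
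non--trivial linear combination of the chosen sections has its value of $v$ in
$\Sigma$, so their restrictions to $V$ are linearly independent. By
(\ref{face}),
$$
h^0\bigl(V,(n+n_0)A|V\bigr)\ge\mu\,Q\,\frac{n^k}{k!}+O(n^{k-1}).
$$
As $A$ is nef, the left side is $(A^k\cdot V)n^k/k!+O(n^{k-1})$ by asymptotic
Riemann--Roch \cite[1.4.41]{L1}. This proves the first inequality.

None of the chosen sections vanishes on $V$, so each has order at most
$(n+n_0)\alpha(V)$ at $\eta$. Thus $|u|\le(n+n_0)\alpha(V)$ for every
$u\in\Gamma'_n\cap\nn^{J_1}$, and this set has at most
$\alpha(V)^kn^k/k!+O(n^{k-1})$ elements. Comparison with (\ref{face}) proves
the second inequality.
\done

\pf{Theorem \ref{main}}
The case $k=d$ is (\ref{H}), so assume that $c=d-k\ge1$. Given $\lambda>0$, take
$r=\lceil e^{\lambda d}A^d\rceil$. Then $r>A^d$ and $\theta\le e^{-\lambda}$, so
Theorem \ref{many} gives
$$
m_r(A)\le e^{-\lambda}\left(1+\frac2\lambda\right).
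$$
Also $r/A^d\le e^{\lambda d}+1$, because $A^d\ge1$. The number $Q$ of Lemma
\ref{count} therefore satisfies
\begin{equation}\label{Q}
\frac1Q\le\left(1+e^{-\lambda d}\right)\binom dk\,e^{\lambda k}
\left(1+\frac2\lambda\right)^{c}.
\end{equation}
For $\lambda=1$ the right side is at most $2\cdot2^{d-1}\cdot3^d=6^d$. This
gives the first bound.

For the second take $\lambda=\sqrt{2c/k}$. Then
$$
e^{\lambda k}(1+2/\lambda)^c\le e^{\lambda k+2c/\lambda}=e^{2\sqrt{2kc}}.
$$
With $w=\sqrt{k/c}$ we have
$$
\binom dk\le\frac{(1+w)^d}{w^k}=(1+1/w)^k(1+w)^c\le e^{2\sqrt{kc}}.
$$
Finally $d\ge2\sqrt{kc}$ implies $\lambda d>2$, so
$1+e^{-\lambda d}<e^{0.14}$. Since $2\sqrt2+2+0.14<5$ and $kc\ge1$, the right
side of (\ref{Q}) is at most $e^{5\sqrt{kc}}$.
\done

The same two choices of $r$ in the second inequality of Lemma \ref{count},
together with (\ref{rr}) when $k=d$, bound the successive minima:
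\begin{equation}\label{minima}
\alpha_k\ge6^{-d/k}\qquad\mbox{and}\qquad
\alpha_k\ge\exp\left(-5\sqrt{d/k-1}\right),\qquad1\le k\le d .
\end{equation}

\pf{Corollary \ref{curves}}
Let $B$ be the intersection of the supports of all $D\in|A|_\qq$ with
$\mult_\eta(D)>t$. A curve $C\ni\eta$ not contained in such a $D$ has
$A\cdot C>t\,\mult_\eta(C)$. So every curve in the statement lies in an
irreducible component $V$ of $B$ through $\eta$. By definition
$\alpha(V)\le t$, and hence $\alpha_k\le t$ for $k=\dim V$. The second
inequality in (\ref{minima}) gives $d/k-1\ge(\log t)^2/25$. For $t=1/36$ the
first gives $k\le d/2$.
\done

\section{Subvarieties of small dimension}

When $k/d$ is small it is more efficient to work with the minima $\alpha_i$ at
a single point, and to use the other points only to absorb the volume of $A$.
This leads to an upper bound for the degree of a subvariety in which $A^d$ does
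not appear.

\begin{lemma}\label{deg}
Let $V\ni\eta$ be a subvariety of dimension $k\ge1$ and put $t=\alpha(V)$.
Assume that $t<\alpha_i$ for all $i>k$. Then for every $a>0$
$$
A^k\cdot V\le a^k\left(1+\frac ta\right)^d
\prod_{i=k+1}^d\left(1+\frac a{\alpha_i-t}\right).
$$
\end{lemma}

\pf{Lemma \ref{deg}}
If $k=d$ then $A^d\le t^d$ by (\ref{rr}), so assume that $k<d$. Let $r\ge1$ be
the integer with
$$
(r-1)(a+t)^d<A^d\le r(a+t)^d .
$$
Choose conjugates $(\eta_j,V_j)$ of $(\eta,V)$ successively, for $1\le j\le r$,
so that $(\eta_1,\dots,\eta_j)$ is generic and
$\eta_j\notin V_1\cup\dots\cup V_{j-1}$. The $V_j$ are then distinct.

Fix $j$. For large $n$, the system of sections of $nA$ with order at least
$n(a+t)$ at the $r-1$ points $\eta_l$, $l\ne j$, is non--zero. Its base locus
is defined over the field generated by $K$ and these $r-1$ points, so it does
not contain $\eta_j$. Hence there is an $F_j\in|A|_\qq$ which misses $\eta_j$
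and has multiplicity at least $a+t$ at the other points. Lemma \ref{diff},
applied to the single point $\eta_l$, gives $\ord_{V_l}(F_j)\ge a$ for
$l\ne j$.

Take $\delta>0$ so small that $a_i=\alpha_i-\delta-t>0$ for all $i>k$. Let
$W\supset V_j$ be a subvariety of dimension $i>k$. There is a $G\in|A|_\qq$ not
containing $W$ with $\mult_{\eta_j}(G)\ge\alpha_i-\delta$, and Lemma \ref{diff}
gives $\ord_{V_j}(G)\ge a_i$. The divisor
$$
D=\frac{a\,G+a_iF_j}{a+a_i}\in|A|_\qq
$$
does not contain $W$, and it has order at least $aa_i/(a+a_i)$ along each of
$V_1,\dots,V_r$. By Lemma \ref{bez},
$$
r\,(A^k\cdot V)\prod_{i=k+1}^d\frac{aa_i}{a+a_i}\le A^d\le r(a+t)^d .
$$
Cancel $r$ and let $\delta\ra0$.
\done

\pf{Theorem \ref{small}}
For $0<u\le d$ put $\ell(u)=3+\log(d/u)$ and $g(u)=\exp(-\ell(u)^2)$. The
function $g$ is increasing. We first prove that
\begin{equation}\label{g}
\alpha_k\ge g(k),\qquad1\le k\le d .
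\end{equation}
Suppose not, and let $k$ be the largest index at which $g(k)-\alpha_k$ attains
its maximum. Then $\alpha_k<g(k)$, and $\alpha_i-\alpha_k>g(i)-g(k)$ for $i>k$.
So we can choose $V\ni\eta$ of dimension $k$ such that $t=\alpha(V)$ satisfies
$$
t<g(k)\qquad\mbox{and}\qquad\alpha_i-t>g(i)-g(k)\quad\mbox{for } i>k .
$$
Write $\ell=\ell(k)$, $M=d/k=e^{\ell-3}$, and $p=\ell+3\ge6$. We apply Lemma
\ref{deg} with $a=Mg(k)$. For the first two factors,
\begin{equation}\label{two}
k\log a+d\log(1+t/a)\le k(\ell-3-\ell^2)+k .
\end{equation}
For $i>k$ we have $\ell^2-\ell(i)^2=(\ell+\ell(i))\log(i/k)\ge p\log(i/k)$, and
so
$$
\alpha_i-t>g(k)\left((i/k)^p-1\right)\ge g(k)\left(\frac{i-k}k\right)^p .
$$
Consequently
$$
\sum_{i=k+1}^d\log\left(1+\frac a{\alpha_i-t}\right)
\le k\int_0^\infty\log(1+Mu^{-p})\,du=\frac{k\pi M^{1/p}}{\sin(\pi/p)} .
$$
Since $p\ge6$ we have $\sin(\pi/p)\ge3/p$. Since $e^u\le1+2u$ on $[0,1]$ we
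have $M^{1/p}\le3(\ell-1)/p$. So the last sum is at most $k\pi(\ell-1)$. Adding
this to (\ref{two}) gives
$$
\frac1k\log(A^k\cdot V)\le-2-(\ell-1)(\ell-\pi).
$$
The right side is negative for $\ell\ge3$. This contradicts (\ref{H}) and
proves (\ref{g}).

Now let $V\ni\eta$ be any subvariety, of dimension $k\ge1$. There are divisors
in $|A|_\qq$ not containing $V$ whose multiplicity at $\eta$ is at least
$\alpha_k-\delta$, for any $\delta>0$. Intersecting with them, using
(\ref{fulton}) and the nefness of $A$, we obtain by induction on $k$
$$
A^k\cdot V\ge\alpha_1\cdots\alpha_k\,\mult_\eta(V).
$$
By (\ref{g}),
$$
-\log(\alpha_1\cdots\alpha_k)\le\int_0^k\ell(u)^2\,du
=k\left(\ell(k)^2+2\ell(k)+2\right)\le k\,(\ell(k)+2)^2,
$$
and the theorem follows.
\done

We close with the example promised in the introduction, which shows how much
can be deduced from (\ref{H}). Let $(X,\Theta)$ be the Jacobian of a very
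general hyperelliptic curve of genus $d\ge3$. The monodromy group of the family
has finite index in ${\rm Sp}(2d,\zz)$ \cite{AC}. Hence the class of a
$k$--dimensional subvariety $V$ is proportional to $\Theta^{d-k}$, and so it is
a positive integer multiple of the indivisible class $\Theta^{d-k}/(d-k)!$.
Therefore
$$
\Theta^k\cdot V\ge\frac{d!}{(d-k)!}\ge(d!)^{k/d}\ge\left(\frac d3\right)^k,
$$
and the ample $\qq$--divisor $A=(3/d)\Theta$ satisfies (\ref{H}).

Let $k=2h$ with $0<k<d$, and let $W_k$ be the locus of effective divisor classes
of degree $k$. Poincar\'e's formula gives $\Theta^k\cdot W_k=d!/(d-k)!$, so
$A^k\cdot W_k\le3^k$. By Kempf's singularity theorem
\cite[Chapter VI, \S2]{ACGH}, the multiplicity of $W_k$ at the point
$h\,g^1_2$ is $\binom{d-h}h\ge(d/k)^{k/2}$. Translating this point to $\eta$, we
find
$$
\epsilon_1(\eta,A)\le\epsilon_k(\eta,A)\le3\sqrt{k/d}.
$$
Thus any lower bound for $\epsilon_k$ which rests only on (\ref{H}) must tend
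to zero with $k/d$. Taking $k$ close to $d/25$ shows that, in this generality,
the ratio of multiplicity to degree can be exponential in $d$. The divisor $A$
is not integral, so the example places no restriction on line bundles. It does
show that a dimension--free bound for curves would have to use integrality in
some further way.

\end{document}
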